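\documentclass{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bv}{\mathbf v}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\epsilon}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Two-ends restriction estimates for quadratic manifolds]{Two-ends restriction estimates for quadratic manifolds of arbitrary codimensions}
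\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a restriction estimate for all quadratic manifolds which strengthens the theorem of Gan, Guth and Oh. It gives the sharp $L^p\to L^p$ range for the manifolds $(\xi,\xi\xi^*)$, where $\xi$ is a real, complex or quaternionic matrix with at least two rows. For good manifolds of codimension two it lowers the exponent $2+\frac6d+O(d^{-2})$ to $2+\frac{16}{3d}$. We also disprove the conjectures of Gan, Guth and Oh on the optimal range, and we find the true critical exponent for an infinite family of counterexamples. The new ingredients are a pruning lemma for planes and an induction on scales in phase space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Let $\bQ=(Q_1,\dots,Q_n)$ be real quadratic forms on $\R^d$, and let $\cM\subset\R^{d+n}$ be their graph. With $e(u)=e^{2\pi iu}$, put
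\[
Ef(x,y)=\int f(\xi)\,e\big(x\cdot\xi+y\cdot\bQ(\xi)\big)\,d\xi,\qquad (x,y)\in\R^d\times\R^n .
\]
Stein's restriction problem for $\cM$ asks for which $p$ one has
\begin{equation}\label{res}
\|Ef\|_{L^p(\R^{d+n})}\le C_p\|f\|_p\qquad\text{for all $f$ supported in }[0,1]^d .
\end{equation}

For the paraboloid, much of the progress came from the broad-narrow analysis of Bourgain and Guth \cite{BG} and, later, from the two-ends method of Wang and Wu \cite{WW}. The full range for the paraboloid follows from the recent preprint \cite{OAI}; see also \cite{Wang}. We do not use that work.

The case $n\ge2$ goes back to Christ \cite{Christ} and Mockenhaupt \cite{Moc}. Particular classes of manifolds are treated in \cite{BL,BLL,GO,CMP,DV}, and the various notions of curvature are compared in \cite{CLMP}. An estimate for every $\bQ$ was proved in \cite{GOZZK}. To our knowledge, the strongest estimate in this generality is that of Gan, Guth and Oh \cite{GGO}, who extended the whole broad-narrow analysis to arbitrary codimension.

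Let us explain where that argument loses. Its narrow case uses $\ell^p$ decoupling, which is efficient only when very many wave packets pass through a typical point. For hypersurfaces, Wang and Wu avoid this loss. If a tube contributes near one point only, they induct on the scale. If it has two ends, they bound the number of tubes through a point and apply refined decoupling. The simplest such bound is Bourgain's bush estimate \cite{Bou1}, which rests on the fact that two points determine a line.

In codimension $n$, a wave packet lives near an $n$-plane
\[
\{(x,y):x+H(y)\xi=v\},\qquad H(y):=\text{the Hessian matrix of }y\cdot\bQ .
\]
Two points $(x,y)$ and $(x',y')$ determine this plane only if $H(y-y')$ is invertible. So there are intermediate cases between one end and two ends, in which a packet contributes along a variety where all the matrices $H(y-y')$ are singular. These cases occur in the extremal examples. We isolate them with a pruning lemma. We then treat them by an induction on scales which records the $L^2$ mass of $f$ in phase space cubes of all sizes.

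\subsection{Main results}

Our theorem involves three quantities. The first is taken from \cite{GGO}. Write $\pi_{V_\xi}$ for the orthogonal projection onto the tangent space of $\cM$ at $(\xi,\bQ(\xi))$.

\begin{definition}
For $2\le k\le d+1$ and $0\le m\le d+n$, let $X(\cM,k,m)$ be the largest integer $X$ such that $\{\xi\in\R^d:\dim\pi_{V_\xi}(V)<X\}$ has dimension at most $k-2$ for every $m$-dimensional subspace $V\subset\R^{d+n}$. We also put $X(\cM,d+2,m)=m$.
\end{definition}

Let $\cP(\delta)$ be the set of dyadic cubes of side $\delta$ in $[0,1]^d$.

\begin{definition}[Decoupling exponent]\label{defdec}
For $1\le q\le p$ and $0\le j\le d$, let $\Dec_{q,p}(\cM|_{L_j})$ be the infimum of the numbers $\Gamma$ with the following property. For every $C_0\ge1$,
\[
\Big\|\sum_\tau F_\tau\Big\|_p\lesssim_{C_0}\delta^{-\Gamma}\Big(\sum_\tau\|F_\tau\|_p^q\Big)^{1/q}
\]
whenever the cubes $\tau\in\cP(\delta)$ lie within $C_0\delta$ of an affine $j$-plane and $\widehat{F_\tau}$ is supported in $\{(\xi,\zeta):\xi\in C_0\tau,\ |\zeta-\bQ(\xi)|\le C_0\delta^2\}$. For $j=d$ we write $\Dec_{q,p}(\cM)$.
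\end{definition}

For $q=p$ this is the exponent used in \cite{GGO}, written in the standard equivalent form with Fourier supports. The third quantity measures the degenerate directions of $H$.

\begin{definition}
For $0\le i\le d$, let $Y(\cM,i)$ be the largest dimension of a linear subspace of $\R^n$ on which $\rank H(y)\le i$.
\end{definition}

\begin{theorem}\label{main}
Let $d,n\ge1$, $2\le p<\infty$ and $p'\le q\le p$. Let $2\le k\le d+2$ and $0\le\rho\le d$ be integers. Then for every $\e>0$, $R\ge1$ and $f$ supported in $[0,1]^d$,
\[
\|Ef\|_{L^p(B_R)}\lesssim_\e R^\e\big(R^{\alpha_1}+R^{\alpha_2}+R^{\alpha_3}\big)\|f\|_p ,
\]
where
\begin{align*}
\alpha_1&=\frac{d+n}p-\frac d2+\frac12\Dec_{q,p}(\cM|_{L_{k-2}})+\frac{2d-\rho}4\Big(\frac1q-\frac1p\Big),\\
\alpha_2&=\max_{0\le m\le d+n}\Big(\frac mp-\frac{X(\cM,k,m)}2\Big),\\
\alpha_3&=\max_{0\le i<\rho}\Big(\frac{Y(\cM,i)}p-\frac i2\Big(\frac12-\frac1p\Big)\Big)\qquad(\alpha_3=0\text{ if }\rho=0).
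\end{align*}
\end{theorem}

The exponents $\alpha_1$ and $\alpha_2$ come from the narrow and broad parts of the packets that have two ends of rank at least $\rho$. The exponent $\alpha_3$ comes from the remaining packets.

Take $q=p$ and $\rho=0$. In this notation the main theorem of \cite{GGO} is the bound $R^\e(R^{2\alpha_1}+R^{\alpha_2})$. Since $\alpha_2\ge0$, it is contained in Theorem \ref{main}. The improved global estimates below come from taking $q<p$ and $\rho=d$.

\subsection{Examples}

A \emph{Clifford system} on $\R^d$ is a family of real symmetric $d\times d$ matrices $A_j$ with $A_j^2=I$ and $A_iA_j=-A_jA_i$ for $i\ne j$.

\subsubsection{Symmetric cones}

We consider the quadratic maps attached to the cones of positive matrices and to the light cone.
\begin{itemize}
\item[(a)] Let $\F\in\{\R,\mathbb C,\mathbb H\}$, $a=\dim_\R\F$, $r\ge2$ and $m\ge1$. For $\xi\in\F^{r\times m}$, let $\bQ(\xi)$ be the Hermitian matrix $\xi\xi^*$. Here $d=arm$.
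\item[(b)] Let $n\ge3$ and $\bQ(\xi)=(|\xi|^2,A_1\xi\cdot\xi,\dots,A_{n-1}\xi\cdot\xi)$ for a Clifford system on $\R^d$. Here we put $r=2$ and $a=n-2$.
\end{itemize}
In both cases $n=r+ar(r-1)/2$.

\begin{theorem}\label{cones}
In cases \textup{(a)} and \textup{(b)}, the estimate \eqref{res} holds if and only if
\[
p>2+\frac{4n-2r}d .
\]
\end{theorem}

For real $r\times m$ matrices the range is $p>2+\frac{2r}m$. The excluded case $r=1$ is the paraboloid. The case $m=1$ is the manifold of maximal codimension, settled in \cite{Moc,BL}. A simple new case is
\[
(u,v,|u|^2,u\cdot v,|v|^2),\qquad u,v\in\R^m,\qquad p>2+\tfrac4m .
\]
At even integers $p$, positivity reduces the $L^\infty\to L^p$ estimate to a single bump function. We know of no earlier case of Theorem \ref{cones} in which the critical exponent is not an even integer. Remark \ref{compare} shows that for real matrices with $m>r$ the theorem of \cite{GGO} does not reach this range.

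\subsubsection{Codimension two}

Following \cite{GGO}, call $\cM$ \emph{good} if $\bQ=(\sum a_i\xi_i^2,\sum b_i\xi_i^2)$ with all $a_i>0$ and $a_ib_j\ne a_jb_i$ for $i\ne j$.

\begin{theorem}\label{good}
If $\cM$ is good and $d\ge4$, then \eqref{res} holds for $p>2+\frac{16}{3d}$.
\end{theorem}

The exponent in \cite[Theorem 1.12]{GGO} is
\[
\min_{3\le k\le d+1}\max\Big(2+\frac4{k-1},\,2+\frac8{2d-k+2}\Big)\ge2+\frac{12}{2d+1}.
\]
So Theorem \ref{good} is strictly better for every $d\ge5$. It falls short of the conjectured range $p>2+\frac4d$.

\subsection{Necessary condition}

One would like to know the optimal range for every $\bQ$. Conjecture 1.15 of \cite{GGO} asserts that \eqref{res} holds as soon as it holds for one smooth bump function adapted to $[0,1]^d$. Conjecture 1.16 asserts that bump functions adapted to rectangles decide all $L^q\to L^p$ estimates. Both conjectures are false.

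\begin{theorem}\label{counter}
Let $A_1,\dots,A_n$ be a Clifford system on $\R^d$ with $n\ge3$, and let $Q_j(\xi)=\frac12A_j\xi\cdot\xi$.
\begin{enumerate}
\item If $p>2+\frac{2n}d$, then \eqref{res} holds uniformly for bump functions adapted to rectangles.
\item If $2\le p<2+\frac{4(n-1)}d$, then \eqref{res} fails, even with $\|f\|_\infty$ on the right.
\item If $n=8j+1$ and $d=16^j$ for some $j\ge1$, or if $2\bQ$ is the Hopf map $(z_1,z_2)\mapsto(|z_1|^2-|z_2|^2,2z_1\bar z_2)$ on $\mathbb C^2$, then \eqref{res} holds for all $p>2+\frac{4(n-1)}d$.
\end{enumerate}
\end{theorem}

The Hopf map gives a four-dimensional manifold in $\R^7$ whose predicted critical exponent is $7/2$ and whose true critical exponent is $4$. For $(d,n)=(256,17)$ these numbers are $2+\frac{17}{128}$ and $\frac94$.

The obstruction is that \eqref{res} implies
\begin{equation}\label{chirp}
\sup_{S=S^T}\int_{\R^n}\det\big(I+(S+H(y))^2\big)^{-\frac{p-2}4}\,dy<\infty ,
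\end{equation}
while a bump function only tests $S=0$. The mechanism is close to Bourgain's counterexample to H\"ormander's conjecture \cite{Bou2}. We do not know whether \eqref{chirp} determines the critical exponent for every $\bQ$.

\subsection{Notations}

Implicit constants may depend on $\bQ,p,q$ and $\e$, but constants in exponents of the form $O(\e)$ do not depend on $\e$. Dyadic cubes are half-open. We write $z=(x,y)$ and
\[
s=\tfrac p2-1,\qquad t=\tfrac pq-1\in[0,2s],\qquad\Gamma=\Dec_{q,p}(\cM|_{L_{k-2}})\in[0,d].
\]
We also put $\beta_j=p\alpha_j$ and $\beta=\max_j\beta_j\ge0$. Thus
\begin{equation}\label{betas}
2\beta_1=2n-2ds+p\Gamma+\big(d-\tfrac\rho2\big)t,\qquad\beta_3=\max_{i<\rho}\big(Y(\cM,i)-\tfrac{is}2\big).
\end{equation}
The set of dyadic cubes of side $\si$ in $\R^{2d}$ is $\cD(\si)$, and $w_U$ is the center of $U$. For $w=(\xi,v)\in\R^{2d}$ put
\[
\pi_y(w)=v-H(y)\xi .
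\]
At a scale $R\in\{4,4^2,\dots\}$, the letter $\si$ ranges over the dyadic numbers in $[R^{-1/2},1]$.

\section{A weighted broad-narrow estimate}

In this section we run the broad-narrow analysis of \cite{BG,GGO} with a weight that counts wave packets. The result, Proposition \ref{weighted}, is a variant of the refined decoupling theorem of \cite{GIOW}, which was also observed by Du and Zhang.

Fix $\phi\in C_c^\infty((-1,1)^d)$ with $\|\phi\|_2=1$. For $w=(\xi,v)$ define
\[
\phi^R_w(\zeta)=R^{3d/4}\phi\big(R^{1/2}(\zeta-\xi)\big)e(-Rv\cdot\zeta),\qquad T_Rg=\int_{\R^{2d}}g(w)\phi^R_w\,dw .
\]
By Plancherel's theorem, $T_R^*:L^2(\R^d)\to L^2(\R^{2d})$ is an isometry. So $T_R$ is a contraction and $T_RT_R^*=I$. Integration by parts gives
\begin{equation}\label{decay}
|E\phi^R_w(x,y)|\lesssim_NR^{d/4}\Big(1+\frac{R^{1/2}|x/R-\pi_{y/R}(w)|}{1+|y|/R}\Big)^{-N}.
\end{equation}
We say that $g\in L^2(\R^{2d})$ is \emph{$R$-admissible} if it is supported where $|\xi|_\infty\le1+4R^{-1/2}$. A cube $U$ is \emph{active} if $\|g\|_{L^2(U)}>0$.

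\begin{proposition}\label{weighted}
Let $g$ be $R$-admissible, let $J\subset[0,1]^n$ be a cube, and let $\Lambda\ge1$. Suppose that numbers $c_U\in[R^{-d},1]$ satisfy
\begin{equation}\label{mult}
\sum_{\substack{U\in\cD(\si)\ \mathrm{active}\\|\pi_y(w_U)-x|\le\si}}c_U\le\Lambda\qquad\text{for all }\si,\ x\in\R^d,\ y\in J .
\end{equation}
Then for every $\e>0$,
\[
\int_{\R^d\times RJ}|ET_Rg|^p\lesssim R^\e\Lambda^t\sum_\si\si^{ds-2n-p\Gamma}(\si^2R)^{\beta_2}\sum_{U\in\cD(\si)}c_U^{-t}\|g\|^p_{L^2(U)} .
\]
\end{proposition}

\subsection{One step of the broad-narrow analysis}

In this subsection $K$ is dyadic, $f_\tau\in L^2$ is supported in $3\tau$ for each $\tau\in\cP(1/K)$, and $B\subset\R^{d+n}$ is a cube of side $K^2$ and center $z_B$. We put $W_B(z)=(1+|z-z_B|/K^2)^{-N}$, where $N$ is arbitrary.

\begin{lemma}\label{variety}
Let $Z\subset\R^d$ belong to a fixed semi-algebraic family of sets of dimension at most $k-2$. If $3\tau$ meets $Z$ for every $\tau\in\cT\subset\cP(1/K)$, then
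\[
\Big\|\sum_{\tau\in\cT}Ef_\tau\Big\|_{L^p(B)}\lesssim_NK^{\Gamma+\e}\Big(\sum_{\tau\in\cT}\|Ef_\tau\|^q_{L^p(W_B)}\Big)^{1/q}.
\]
\end{lemma}

\begin{proof}
We use the decomposition of Kurdyka and Parusi\'nski \cite{KP}. It says that a semi-algebraic family of subsets of $\R^d$ splits into finitely many such families with the following property: any two points $\xi,\xi'$ of a member are joined, within that member, by an arc of length at most $C_d|\xi-\xi'|$. The constant $C_d$ depends only on $d$.

Fix a large dyadic $K_*$. Split $Z$, uniformly in the family, into semi-algebraic $C^1$ manifolds, on each of which the tangent vectors are within angle $(C_dK_*)^{-1}$ of one $(k-2)$-dimensional subspace $L$. Then apply the decomposition above. We get $O_{K_*}(1)$ pieces, on each of which
\[
\dist(\xi-\xi',L)\le|\xi-\xi'|/K_* .
\]
By the triangle inequality we may assume that $Z$ is a single piece.

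Multiply each $Ef_\tau$ by a Schwartz function adapted to $B$ with Fourier support in a ball of radius $K^{-2}$. Consider a dyadic cube of side $\lambda\ge K_*/K$. Its subcubes of side $\lambda/K_*$ that contain an element of $\cT$ lie within $O_d(\lambda/K_*)$ of a translate of $L$. After parabolic rescaling, Definition \ref{defdec} decouples these subcubes at the cost $C_\e K_*^{\Gamma+\e/2}$. This is at most $K_*^{\Gamma+\e}$ if $K_*$ is large. Iterate, and use the triangle inequality for the last incomplete step.
\end{proof}

For $k\le d+1$ put $Z_V=\{\xi:\dim\pi_{V_\xi}(V)<X(\cM,k,\dim V)\}$. These sets form a semi-algebraic family of sets of dimension at most $k-2$. The family is invariant under translations and dilations, because $\dim\pi_{V_\xi}(V)=\dim V-\dim(V\cap V_\xi^\perp)$ and these symmetries act linearly on the normal spaces.

Call $\cT\subset\cP(1/K)$ \emph{broad} if $\#\cT\ge p$, the cubes $3\tau$ are disjoint, and each $Z_V$ meets at most $\e\#\cT$ of them. If $k=d+2$, no family is called broad.

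\begin{lemma}\label{onestep}
We have
\[
\Big\|\sum_\tau Ef_\tau\Big\|_{L^p(B)}\lesssim_NK^{\Gamma+2\e}\Big(\sum_\tau\|Ef_\tau\|^q_{L^p(W_B)}\Big)^{1/q}+K^{2d}\max_{\cT\ \mathrm{broad}}\prod_{\tau\in\cT}\|Ef_\tau\|_{L^p(B)}^{1/\#\cT}.
\]
Moreover, if $\cT$ is broad and a cube $\Omega$ of side $R_1$ is tiled by cubes $B$, then
\begin{equation}\label{broad}
\sum_{B\subset\Omega}\prod_{\tau\in\cT}\|Ef_\tau\|_{L^p(B)}^{p/\#\cT}\lesssim_KR_1^{\beta_2+O(\e)}\max_{\tau\in\cT}\|f_\tau\|_2^p .
\end{equation}
\end{lemma}

\begin{proof}
For $k=d+2$, use Lemma \ref{variety} with $Z=\R^d$. Let $k\le d+1$. After splitting into $3^d$ classes, we may assume that the cubes $3\tau$ are disjoint. Call $\tau$ significant if $\|Ef_\tau\|_{L^p(B)}$ is at least $K^{-d}$ times the largest such norm. The other cubes contribute at most that largest norm.

If the significant cubes contain a broad family, the second term bounds the left hand side. Otherwise, in any set of at least $p$ significant cubes, more than an $\e$-fraction have $3\tau$ meeting a single $Z_V$. Removing such groups one at a time, we get $O_\e(\log K)$ groups and fewer than $p$ further cubes. Lemma \ref{variety} now gives the first inequality.

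For \eqref{broad} we use \cite[Theorem 1.8]{GGO}. It states that if $\tau_1,\dots,\tau_M\in\cP(1/K)$, each $Z_V$ meets at most $\e M$ of them, and $2\le p\le2M$, then
\[
\Big\|\prod_j|E(f1_{\tau_j})|^{1/M}\Big\|_{L^p(\Omega)}\lesssim_KR_1^{\alpha_2+O(\e)}\prod_j\|f\|_{L^2(\tau_j)}^{1/M}.
\]
Split each $3\tau$ into $3^d$ cubes and rescale $[-1,3]^d$ to $[0,1]^d$. This gives the same bound for $(f_\tau)_{\tau\in\cT}$, with $M=\#\cT$. Since $Ef_\tau$ has bounded Fourier support, for $z\in B$ we have
\[
\sup_B|Ef_\tau|^{p/M}\lesssim_K\int|Ef_\tau(z+z_\tau)|^{p/M}(1+|z_\tau|)^{-d-n-1}\,dz_\tau .
\]
Multiply over $\tau$ and integrate over $z\in\Omega$. A translation of $Ef_\tau$ is a modulation of $f_\tau$, so \eqref{broad} follows.
\end{proof}

\subsection{Proof of Proposition \ref{weighted}}

It suffices to prove the bound with $R^{O(\e)}$ in place of $R^\e$. The right hand side is at least $\sum_{P\in\cD(1)}\|g\|^p_{L^2(P)}$. Let $v_P$ be the $v$-coordinate of $w_P$. By \eqref{decay}, for $y\in[0,R]^n$ and $|x/R-v_P|\ge C$,
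\[
|ET_R(g1_P)(x,y)|\lesssim_N\big(R^{1/2}|x/R-v_P|\big)^{-N}\|g\|_{L^2(P)} .
\]
So we may assume that $g$ is supported in one cube $P$. After translating and normalizing, $P=\tau_0\times[0,1)^d$ and $\|g\|_2=1$, and we only need to integrate over $|z|\lesssim R$. We call an error \emph{negligible} if it is $O(R^{-C_1})$, where $C_1=C_1(d,p)$ is large.

For a dyadic cube $\tau\subset\tau_0$ of side at least $R^{-1/2}$, put $f_\tau=T_R(g1_{\tau\times\R^d})$. This function is supported in $3\tau$. We ignore the cubes with $g1_{\tau\times\R^d}=0$. Define
\[
h_\tau(z)=\sum_\si\sum_{\substack{U\in\cD(\si)\text{ active}\\U\subset\tau\times\R^d}}c_U\Big(1+\frac{|x/R-\pi_{y/R}(w_U)|}\si\Big)^{-2d},\qquad I(\tau)=\int|Ef_\tau|^p\,h_\tau^{-t}\,W,
\]
where $W(z)=(1+|z|/R)^{-N_0}$. Since $h_\tau\gtrsim R^{-2d}(1+|z|/R)^{-2d}$, we can choose $N_0=N_0(\e)$ so that the region $|z|>R^{1+\e}$ is negligible. By \eqref{mult}, $h_{\tau_0}\lesssim\Lambda\log R$ on $\R^d\times RJ$. So the integral in question is at most $C(\Lambda\log R)^tI(\tau_0)$.

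Let $\tau$ have side $\si$ and corner $\xi_\tau$. We rescale by
\[
\xi=\xi_\tau+\si\xi',\qquad z'=\big(\si(x+H(y)\xi_\tau),\si^2y\big).
\]
If the rescaled functions are normalized in $L^2$, the $p$th power of an $L^p$ norm in $z$ is $\si^{ds-2n}$ times the corresponding one in $z'$.

Suppose that $\si\ge K^2R^{-1/2}$, and let $\tau'$ run over the subcubes of $\tau$ of side $\si/K$. Between two points $z_1'$ and $z_2'$, each of the weights $h_\tau^{-t}W$ and $h_{\tau'}^{-t}W$ changes by a factor $\lesssim(1+|z_1'-z_2'|/K^2)^{2dt+N_0}$. Also $\sum_{\tau'}h_{\tau'}\le h_\tau$, so H\"older's inequality gives
\[
h_\tau^{-t}\Big(\sum_{\tau'}u_{\tau'}^q\Big)^{p/q}\le\sum_{\tau'}h_{\tau'}^{-t}u_{\tau'}^p\qquad\text{for all }u_{\tau'}\ge0 .
\]
Tile the $z'$-space by cubes $B$ of side $K^2$ and apply Lemma \ref{onestep} with $N=2dt+N_0+d+n+1$. Take $p$th powers, multiply by $(h_\tau^{-t}W)(z_B)$, and sum over $B$. If $K=K(\e)$ is large enough to absorb the constants, we obtain
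\begin{equation}\label{iter}
I(\tau)\le K^{p\Gamma+3p\e}\sum_{\tau'}I(\tau')+C_K\mathrm{Br}(\tau),
\end{equation}
where, with norms taken in the original variables,
\[
\mathrm{Br}(\tau)=\sum_{\cT\text{ broad}}\sum_B(h_\tau^{-t}W)(z_B)\prod_{\tau'\in\cT}\|Ef_{\tau'}\|_{L^p(B)}^{p/\#\cT}.
\]

To bound $\mathrm{Br}(\tau)$, tile the $z'$-space by cubes $\Omega$ of side $\si^2R$, and keep those that meet $|z|\le R^{1+\e}$. For an active $U\in\cD(\si)$ in $\tau\times\R^d$, write $U\sim\Omega$ if $|x/R-\pi_{y/R}(w_U)|\le R^{2\e}\si$ somewhere on $\Omega$. By \eqref{decay}, the other cubes $U$ contribute $O_N(R^{-N})$ to each $Ef_{\tau'}$ on $\Omega$, for every $N$. Each $U$ is related to $\lesssim R^{O(\e)}$ cubes $\Omega$, and conversely. If $U\sim\Omega$, then $h_\tau\gtrsim R^{-O(\e)}c_U$ on $\Omega$. Hence \eqref{broad} gives, up to a negligible error,
\begin{equation}\label{brbound}
\mathrm{Br}(\tau)\lesssim R^{O(\e)}\si^{ds-2n}(\si^2R)^{\beta_2}\sum_{U\in\cD(\si),\ U\subset\tau\times\R^d}c_U^{-t}\|g\|^p_{L^2(U)} .
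\end{equation}

If $\si<K^2R^{-1/2}$, then $\Omega$ has side $O_K(1)$. The same argument, with the trivial $L^2\to L^\infty$ bound in place of \eqref{broad}, bounds $I(\tau)$ itself by the right hand side of \eqref{brbound}.

Finally, iterate \eqref{iter} from $\tau_0$. The cubes of side $\si$ carry the factor $\si^{-p\Gamma-3p\e}$, and the proposition follows. \qed

\section{Proof of Theorem \ref{main}}

We first state two geometric lemmas, whose proofs are postponed to Section \ref{secprune}.

\begin{definition}
Let $1\le i\le d$ and $\eta\ge0$. A set $\Sigma\subset[0,1]^n$ is \emph{$(i,\eta)$-degenerate} if, for all $y,y'\in\Sigma$, every $i\times i$ minor of $H(y-y')$ has absolute value at most $\eta$. For $i=0$, only the empty set is called degenerate.
\end{definition}

\begin{lemma}[Pruning lemma]\label{prune}
Let $0\le i\le d$, $0<\eta\le1$ and $P\in\cD(\si)$. Let $P_1,P_2,\dots$ be the dyadic subcubes of $P$ of side $\si/K$, in any order. There are $(i,\eta)$-degenerate sets $\Sigma(P_l)$ such that, for all $x\in\R^d$ and $y\in[0,1]^n$,
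\[
\sum_{\substack{l:\ |\pi_y(w_{P_l})-x|\le\si/K\\y\notin\Sigma(P_l)}}l^{-1/2}\le C\eta^{-C}K^{\frac{d-i}2}\log(2K).
\]
The constant $C$ depends only on $\bQ$.
\end{lemma}

\begin{lemma}\label{cover}
Let $1\le i\le d$ and let $K$ be dyadic. An $(i,K^{-2d})$-degenerate set meets $O_\e(K^{Y(\cM,i-1)+\e})$ dyadic cubes of side $1/K$.
\end{lemma}

The induction keeps track of the sums
\[
\cA_\si(g)=\si^{-ds}\sum_{U\in\cD(\si)}\|g\|^p_{L^2(U)} .
\]
Quantities of this kind appear in the wave envelope estimate of \cite{GWZ} and in the wave packet density of \cite{GW}. We will prove that, for all $R_0$-admissible $g$,
\begin{equation}\label{envelope}
\int_{\R^d\times[0,R_0]^n}|ET_{R_0}g|^p\lesssim R_0^{\beta+O(\e)}\max_\si\cA_\si(g).
\end{equation}
This implies Theorem \ref{main}. Indeed, take $g=T_{R_0}^*f$. Then $\|g\|_{L^2(\tau\times\R^d)}\le\|f\|_{L^2(3\tau)}$ for each dyadic $\tau$ of side $\si$, so H\"older's inequality gives
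\[
\cA_\si(g)\le\si^{-ds}\sum_\tau\|f\|^p_{L^2(3\tau)}\lesssim\|f\|_p^p .
\]

\subsection*{Step 1. Setting up the induction}

Fix $0<\e<1/10$ and let $R_0$ be large. For $0\le i\le\rho$, let $K_i$ be the largest power of $4$ not exceeding $R_0^{\e^{\rho+2-i}}$. Put $\eta_0=1$ and $\eta_i=K_{i-1}^{-2d}$ for $i\ge1$. Then $\eta_i^{-1}\log R_0\lesssim K_i^{O(\e)}$.

Passing to a smaller scale will replace $\cA_\si$ by $(\cA_\si\cA_{\si/K})^{1/2}$, where $K$ is one of the $K_i$. This cannot be used when $\si$ is near the uncertainty scale, so we give those $\si$ a small weight. For $u\ge0$ define
\[
\omega(R_0^u)=R_0^{-\varphi(u)},\qquad\varphi(u)=ds\,\e^{-1}(\e-u)_+^2 .
\]
We have $0\le\varphi\le ds\e$, $\varphi''\le2ds/\e$, and $\varphi'\le-ds$ on $[0,\e/2]$. Hence $R_0^{-ds\e}\le\omega\le1$, and
\begin{align}
\omega(\lambda)&\le K^{ds\e}\big(\omega(K\lambda)\,\omega(\lambda/K)\big)^{1/2}&&\text{if }1\le K\le\min(\lambda,R_0^{\e^2}),\label{om1}\\
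\omega(4\lambda)&\ge4^{ds}\omega(\lambda)&&\text{if }4\lambda\le R_0^{\e/2}.\label{om2}
\end{align}
For $R\le R_0$ put
\[
\cW_R(g)=\max_{R^{-1/2}\le\si\le1}\omega(\si^2R)\cA_\si(g).
\]
Since $\cA_\si\le2^{ds}\cA_{2\si}$, it follows from \eqref{om2} that
\begin{equation}\label{attain}
\text{if $R\ge R_0^{\e/2}$, the maximum is attained at some $\si$ with }\si^2R\ge R_0^{\e/2}/4 .
\end{equation}

Let $\cC(R)$ be the smallest constant such that $\int_{\R^d\times[0,R]^n}|ET_Rg|^p\le\cC(R)\cW_R(g)$ for all $R$-admissible $g$. Proposition \ref{weighted} with $c_U=1$ and $\Lambda=CR^{d/2}$ shows that $\cC(R)\lesssim R_0^{O(\e)}$ for $R\le R_0^\e$. We claim that, for $R_0^\e<R\le R_0$,
\begin{equation}\label{rec}
\cC(R)\lesssim R_0^{O(\e)}R^\beta+\sum_{i<\rho}K_i^{\beta+C_2\e}\,\cC(R/K_i),
\end{equation}
with $C_2$ independent of $\e$. For large $R_0$, the sum $\sum_iK_i^{-\e}$ is small enough to absorb the implicit constant. So induction on $R$ gives $\cC(R)\lesssim R_0^{O(\e)}R^{\beta+(C_2+1)\e}$, which proves \eqref{envelope}. It remains to prove \eqref{rec}.

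\subsection*{Step 2. Pruning}

Fix an $R$-admissible $g$. We always list the subcubes $P_l$ of a cube $P$ so that $\mu_l=\|g\|^2_{L^2(P_l)}$ is nonincreasing. Then $l\mu_l\le\|g\|^2_{L^2(P)}$, and so $\sum_ll^s\mu_l^{1+s}\le\|g\|^p_{L^2(P)}$. If the subcubes have side $\si/K$ and $0\le\theta\le1$, H\"older's inequality gives
\begin{equation}\label{holder}
\si^{-ds}\sum_{P\in\cD(\si)}\sum_ll^{s\theta}\|g\|^p_{L^2(P_l)}\le K^{-ds(1-\theta)}\cA_\si(g)^\theta\cA_{\si/K}(g)^{1-\theta}.
\end{equation}

For each level $0\le i\le\rho$ and each $\si$, we apply Lemma \ref{prune} with parameters $(i,\eta_i)$ as follows.
\begin{itemize}
\item If $i<\rho$, we apply it to every $P\in\cD(\si)$, with $K=K_i$.
\item If $i=\rho$, we apply it to every $P\in\cD(1)$, with $K=1/\si$.
\end{itemize}
Fix $w\in\R^{2d}$ and $1\le i\le\rho$. At level $i$, the subcubes containing $w$ have received $O(\log R_0)$ degenerate sets. Let $\Sigma_i(w)$ be the union of the dyadic cubes of side $1/K_{i-1}$ that meet one of these sets. Put $\Sigma_{\rho+1}(w)=[0,1)^n$.

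For each $y\in[0,1)^n$, the sets
\[
G_i(y)=\big\{w:y\in\Sigma_{i+1}(w),\ y\notin\Sigma_1(w)\cup\dots\cup\Sigma_i(w)\big\},\qquad0\le i\le\rho,
\]
partition $\R^{2d}$. The set $G_i(y)$ depends only on the dyadic cube $J$ of side $1/K_i$ that contains $y$. Write $g_{i,J}=g1_{G_i(y)}$. Then
\begin{equation}\label{split}
\int_{\R^d\times[0,R]^n}|ET_Rg|^p\lesssim\sum_{i=0}^\rho\sum_J\int_{\R^d\times RJ}|ET_Rg_{i,J}|^p .
\end{equation}
This splitting has two properties. First, suppose that $g_{i,J}$ does not vanish on a subcube $P_l$ used at level $i$. Then $J$ is disjoint from $\Sigma(P_l)$. Second, Lemma \ref{cover} gives
\begin{equation}\label{fewJ}
\sum_J|g_{i,J}|^2\lesssim K_i^{Y(\cM,i)+O(\e)}|g|^2\qquad\text{for }i<\rho .
\end{equation}

\subsection*{Step 3. The level $i=\rho$}

If $U\in\cD(\si)$ is the $l$th subcube of its unit cube, put $c_U=l^{-1/2}\si^{(d-\rho)/2}\in[R^{-d},1]$. By Lemma \ref{prune} and the first property above, $g_{\rho,J}$ satisfies \eqref{mult} with $\Lambda\lesssim R_0^{O(\e)}$. Apply \eqref{holder} to the unit cubes with $s\theta=t/2$, which is possible because $t\le2s$. We get
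\[
\sum_{U\in\cD(\si)}c_U^{-t}\|g\|^p_{L^2(U)}\le\si^{ds-(d-\rho/2)t}R_0^{ds\e}\,\cW_R(g).
\]
There are $K_\rho^n\le R_0^{n\e}$ cubes $J$. By Proposition \ref{weighted} and \eqref{betas}, the level $\rho$ contributes to \eqref{split} at most a constant times
\[
R_0^{O(\e)}\max_\si\si^{-2\beta_1}(\si^2R)^{\beta_2}\,\cW_R(g)\le R_0^{O(\e)}R^\beta\,\cW_R(g).
\]
This is the first term of \eqref{rec}.

\subsection*{Step 4. Changing the scale}

Fix $i<\rho$, and write $K=K_i$ and $R'=R/K$. Let $y_J\in J$ be the corner of $J$, and define
\[
S_J=T_{R'}^*\,e(Ry_J\cdot\bQ)\,T_R,\qquad\Phi_J(\xi,v)=\big(\xi,K\pi_{y_J}(\xi,v)\big).
\]
The operator $S_J$ is a contraction on $L^2$. Since $K\ge4$, it maps $R$-admissible functions to $R'$-admissible ones. Moreover $ET_Rg(x,Ry_J+y)=ET_{R'}S_Jg(x,y)$. So the level $i$ contributes at most $\cC(R')\sum_J\cW_{R'}(S_Jg_{i,J})$ to \eqref{split}.

By \eqref{attain}, in $\cW_{R'}$ we only need the $\si$ with $\si^2R'\ge K^4$. For these we claim that
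\begin{equation}\label{transfer}
\cA_\si(S_JG)\lesssim\si^{-ds}\sum_{U\in\cD(\si)}\|G\|^p_{L^2(\Phi_J^{-1}U)}\qquad\text{for all }G\in L^2(\R^{2d}).
\end{equation}
The kernel of $S_J$ is $\langle e(Ry_J\cdot\bQ)\phi^R_w,\phi^{R'}_{w'}\rangle$. It vanishes unless $|\xi-\xi'|_\infty\le2R'^{-1/2}\le\si$. By integration by parts it is bounded by
\[
C_NR^{d/4}R'^{3d/4}\big(1+K^{-1}R^{1/2}|v'-K\pi_{y_J}(w)|\big)^{-N}.
\]
Suppose that $U,U'\in\cD(\si)$ are at distance $\lambda\si$, with $\lambda$ larger than a constant. Since $K^{-1}R^{1/2}\si\ge K$, Schur's test shows that $1_{U'}S_J1_{\Phi_J^{-1}U}$ has $L^2$ norm $\lesssim K^{d/4}(\lambda K)^{-3d}\le\lambda^{-3d}$. For the other pairs the norm is at most $1$. Young's inequality on $\mathbb Z^{2d}$ now gives \eqref{transfer}.

\subsection*{Step 5. Closing the induction}

Let $U\in\cD(\si)$. The set $\Phi_J^{-1}U$ meets $O(1)$ cubes $P\in\cD(\si)$. If it meets a subcube $P_l$ of side $\si/K$, then $\pi_{y_J}(w_{P_l})$ lies within $O(\si/K)$ of a point determined by $U$. So, by Lemma \ref{prune}, the sum of $l^{-1/2}$ over those $P_l$ that meet $\Phi_J^{-1}U$ and on which $g_{i,J}$ does not vanish is $\lesssim K^{(d-i)/2+O(\e)}$. By H\"older's inequality,
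\[
\|g_{i,J}\|^p_{L^2(P\cap\Phi_J^{-1}U)}\lesssim K^{\frac{s(d-i)}2+O(\e)}\sum_{l:\ P_l\cap\Phi_J^{-1}U\ne\emptyset}l^{s/2}\|g_{i,J}\|^p_{L^2(P_l)} .
\]
For a given $J$, each $P_l$ meets $O(1)$ of the sets $\Phi_J^{-1}U$. Also, \eqref{fewJ} and $|g_{i,J}|\le|g|$ give
\[
\sum_J\|g_{i,J}\|^p_{L^2(P_l)}\lesssim K^{Y(\cM,i)+O(\e)}\|g\|^p_{L^2(P_l)} .
\]
Sum over $U$, $P$ and $J$, and use \eqref{transfer} and \eqref{holder} with $\theta=1/2$. We obtain
\[
\sum_J\cA_\si(S_Jg_{i,J})\lesssim K^{Y(\cM,i)-\frac{is}2+O(\e)}\big(\cA_\si(g)\,\cA_{\si/K}(g)\big)^{1/2}.
\]
Now apply \eqref{om1} with $\lambda=\si^2R'$, noting that $K\lambda=\si^2R$ and $\lambda/K=(\si/K)^2R\ge1$. Summing over the $O(\log R_0)$ values of $\si$ gives
\[
\sum_J\cW_{R'}(S_Jg_{i,J})\lesssim K^{\beta_3+O(\e)}\,\cW_R(g).
\]
This proves \eqref{rec}, and hence Theorem \ref{main}. \qed

\section{A pruning lemma for planes}\label{secprune}

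Both proofs linearize the minors of $H(y-y')$. A similar device is used by Gressman \cite{Gre}. Let $\bv(y)\in\R^D$ be the vector of all monomials in $y$ of degree at most $d$, including $1$. Each minor of $H(y-y')$ equals $\mathfrak b(\bv(y),\bv(y'))$ for a fixed bilinear form $\mathfrak b$.

\subsection{Proof of Lemma \ref{prune}}

Since $\pi_y$ is linear, we may rescale so that $P=[0,1)^{2d}$. Say that $w$ \emph{passes through} $(x,y)$ if $|\pi_y(w)-x|\le1/K$. At most $O(K^d)$ of the centers $w_{P_l}$ pass through a given point. This proves the case $i=0$.

Let $i\ge1$. We treat each block $2^j\le l<2^{j+1}$ separately. So it suffices, given a set of $N$ centers, to find $(i,\eta)$-degenerate sets $\Sigma(w)$ such that, for all $(x,y)$,
\begin{equation}\label{count}
\#\{w\text{ passing through }(x,y):y\notin\Sigma(w)\}\lesssim\eta^{-C}M,\qquad M:=(NK^{d-i})^{1/2}.
\end{equation}

Put $\kappa=c\eta$, with $c>0$ small. Call $y$ and $y'$ \emph{transverse} if some $i\times i$ minor of $H(y-y')$ exceeds $\kappa^{2D+1}$ in absolute value. In that case the $i$th singular value of $H(y-y')$ is $\gtrsim\kappa^{2D+1}$. If $w=(\xi,v)$ passes through both $(x,y)$ and $(x',y')$, then $|H(y-y')\xi+x-x'|\le2/K$. Each $\xi$ allows $O(1)$ values of $v$. Therefore, for transverse $y$ and $y'$,
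\begin{equation}\label{twopoint}
\#\{w\text{ passing through }(x,y)\text{ and }(x',y')\}\lesssim\eta^{-C}K^{d-i}.
\end{equation}

We now select bushes. Each $w$ carries a list $y_1,y_2,\dots$ of points of $[0,1]^n$, initially empty. Say that $y$ is \emph{new} for $w$ if
\begin{itemize}
\item $y$ is not transverse to any $y_j$ in the list, and
\item $\bv(y)$ is at distance more than $\kappa$ from the span of the vectors $\bv(y_j)$.
\end{itemize}
Suppose that at least $M$ centers pass through some point $(x,y)$ and have $y$ as a new point. Then we record $(x,y)$ and append $y$ to the lists of all these centers. We repeat this as long as possible. No list can be longer than $D$, so the process stops after at most $DN/M$ points have been recorded. Using the final lists, define
\[
\Sigma(w)=\big\{y\in[0,1]^n:\dist\big(\bv(y),\operatorname{span}_j\bv(y_j)\big)\le\kappa\big\}.
\]

We check that $\Sigma(w)$ is degenerate. The vectors $\bv(y_j)$ are bounded and span a parallelepiped of volume at least $\kappa^D$. By Cramer's rule, each $y\in\Sigma(w)$ satisfies $\bv(y)=\sum_jc_j\bv(y_j)+O(\kappa)$ with $|c_j|\lesssim\kappa^{-D}$. No two points of the list are transverse, and $H(0)=0$. So for $y,y'\in\Sigma(w)$, each $i\times i$ minor satisfies
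\[
|\mathfrak b(\bv(y),\bv(y'))|\lesssim\kappa^{-2D}\kappa^{2D+1}+\kappa=2\kappa .
\]
It is at most $\eta$ if $c$ is small.

It remains to prove \eqref{count}. Suppose that $w$ passes through $(x,y)$ and $y\notin\Sigma(w)$. Then either $y$ is new for $w$, or $w$ passes through a recorded point $(x',y')$ with $y'$ transverse to $y$. Fewer than $M$ centers are of the first kind, because the process has stopped. By \eqref{twopoint}, the number of the second kind is
\[
\lesssim\frac NM\,\eta^{-C}K^{d-i}=\eta^{-C}M .
\]
This proves \eqref{count}. \qed

\subsection{Proof of Lemma \ref{cover}}

Write $Y=Y(\cM,i-1)$. First let $\Sigma$ be $(i,0)$-degenerate, and consider
\[
Z=\{y\in\R^n:\bv(y)\in\operatorname{span}\bv(\Sigma)\}\supset\Sigma .
\]
This real variety is defined by polynomials of degree at most $d$. By bilinearity, $\rank H(y-y')\le i-1$ for all $y,y'\in Z$. A tangent vector to a smooth piece of $Z$ is a limit of multiples of such differences. So $\rank H\le i-1$ on each tangent space, and hence $\dim Z\le Y$.

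By Wongkew's theorem \cite{Won}, the $\delta$-neighborhood of such a variety has volume $O(\delta^{n-Y})$ in a fixed ball, with a constant depending only on $d$ and $n$. Thus, for every dyadic $K_*$, the set $\Sigma$ meets at most $C_3K_*^Y$ closed dyadic cubes of side $1/K_*$.

Fix $K_*$ with $C_3\le K_*^\e$. There is $\eta_*>0$ such that the same count holds for all $(i,\eta_*)$-degenerate sets. Otherwise we could pick one point in each cube, let $\eta_*\to0$, and pass to a convergent subsequence. The limit would be an $(i,0)$-degenerate set that meets too many cubes.

Now let $\Sigma$ be $(i,K^{-2d})$-degenerate. We may assume that $K^{-d}\le\eta_*$. The minors are homogeneous of degree $i\le d$. So the part of $\Sigma$ in any dyadic cube of side at least $1/K$ is $(i,\eta_*)$-degenerate after that cube is rescaled to the unit cube. Iterating the count proves the lemma. \qed

\section{Examples}

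In this section we take $k=d+2$ and $\rho=d$. Then $\beta_2=0$. By Theorem \ref{main}, \eqref{betas} and Lemma \ref{removal}, the estimate \eqref{res} holds for all exponents larger than $p$ provided that, for some $q\in[p',p]$,
\begin{equation}\label{crit}
2n-2ds+p\Dec_{q,p}(\cM)+\frac{dt}2\le0\qquad\text{and}\qquad Y(\cM,i)\le\frac{is}2\quad\text{for all }i<d .
\end{equation}

Let $\iota(n')$ be the largest dimension of a subspace of $\R^d$ on which $y\cdot\bQ$ vanishes for all $y$ in some $n'$-dimensional subspace of $\R^n$. Theorem 1.1 of \cite{GOZZK} states that
\[
p\Dec_{2,p}(\cM)=\max_{0\le d'\le d}\ \max_{0\le n'\le n}\big(s(d'-\mathfrak d_{d',n'})-2(n-n')\big).
\]
Here $\mathfrak d_{d',n'}$ is the least number of variables on which $n'$ independent combinations of the $Q_j$ depend after restriction to a $d'$-dimensional subspace. Setting those variables equal to zero shows that $d'-\mathfrak d_{d',n'}\le\iota(n')$. Hence
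\begin{equation}\label{dec2}
p\Dec_{2,p}(\cM)\le\max_{0\le n'\le n}\big(s\,\iota(n')-2(n-n')\big).
\end{equation}

For the lower bounds we use \eqref{chirp}, which we now prove. Suppose that \eqref{res} holds, or just its version with $\|f\|_\infty$ on the right. By translation invariance and the triangle inequality, $\|Ef\|_p\lesssim1$ whenever $|f(\xi)|\le e^{-\pi|\xi|^2}$. Take $f(\xi)=e^{-\pi|\xi|^2}e(S\xi\cdot\xi/2)$. Diagonalizing $S+H(y)$ and computing the Gaussian integrals gives
\[
\int_{\R^d}|Ef(x,y)|^p\,dx=p^{-d/2}\det\big(I+(S+H(y))^2\big)^{-s/2},
\]
and \eqref{chirp} follows.

\subsection{Proof of Theorem \ref{cones}}

Put $b=d/r$ and
\[
s_c=\frac{2n-r}d=\frac{1+a(r-1)}b\ge\frac2b .
\]
In case (a) we identify $y$ with a Hermitian matrix, so that $\rank H(y)=b\rank y$. In case (b), $H(y)$ has rank $b$ on the light cone minus the origin, and rank $d$ off the cone.

\subsubsection*{Necessity}
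In both cases $\{y:\rank H(y)=b\}$ is a conical manifold of dimension $1+a(r-1)=bs_c$. The unit neighborhood of its part with $|y|\sim2^j$ has measure $\gtrsim2^{jbs_c}$. On this set the integrand in \eqref{chirp}, with $S=0$, is $\gtrsim2^{-jbs}$. So the integral diverges for $s\le s_c$.

\subsubsection*{The first condition in \eqref{crit}}
Take $s=s_c$ and $t=2s-2/b$. There is an orthogonal splitting $\xi=(\xi^{(1)},\dots,\xi^{(r)})\in(\R^b)^r$ such that each $|\xi^{(j)}|^2$ lies in the span of $\bQ$. The blocks are the rows in case (a), and the eigenspaces of $A_1$ in case (b).

The theorem of Bourgain and Demeter \cite{BD} gives $\ell^2L^{p_0}$ decoupling with loss $\delta^{-\e}$ for the paraboloid over $\R^b$, where $p_0=2+4/b$. Applying it to one block at a time gives $\Dec_{2,p_0}(\cM)=0$. We interpolate this with the trivial $\ell^1L^\infty$ inequality, using smooth multipliers adapted to the supports in Definition \ref{defdec}. It follows that $\Dec_{q,p}(\cM)=0$ for $\frac1q=1-\frac{p_0}{2p}$, which is our choice of $t$. Finally,
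\[
2n-2ds+\frac{dt}2=2n-ds-r=0 .
\]

\subsubsection*{The second condition in \eqref{crit}}
In case (b), $Y(\cM,i)=0$ for $i<b$. For $b\le i<d$ we have $Y(\cM,i)\le1\le bs_c/2$, because the light cone contains no plane. In case (a), the condition is exactly the following lemma. The proof uses the classical Schur complement argument for spaces of matrices of bounded rank.

\begin{lemma}
Let $\mathcal Y$ be a real vector space of Hermitian $r\times r$ matrices over $\F$ whose maximal rank is $j<r$. Then $\dim\mathcal Y\le\frac j2\big(1+a(r-1)\big)$.
\end{lemma}

\begin{proof}
After a congruence, $\mathcal Y$ contains $y_0=\left(\begin{smallmatrix}\Delta&0\\0&0\end{smallmatrix}\right)$, where $\Delta$ is a diagonal $j\times j$ matrix with diagonal entries $\pm1$. Let $y=\left(\begin{smallmatrix}U&B\\B^*&C\end{smallmatrix}\right)\in\mathcal Y$. For small real $\lambda$, the matrix $y_0+\lambda y$ has rank $j$, so
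\[
\lambda C=\lambda^2B^*(\Delta+\lambda U)^{-1}B .
\]
Expanding in $\lambda$ gives
\begin{equation}\label{schur}
C=0,\qquad B^*\Delta B=0,\qquad B^*\Delta U\Delta B=0 .
\end{equation}
Let $\mathcal B$ be the image, and $\mathcal U$ the kernel, of the map $y\mapsto B$. Each of the $r-j$ columns of $B$ ranges over a real subspace of $\F^j$. Let $L$ be one of these subspaces with the largest dimension $\ell$. Then $\dim\mathcal B\le\ell(r-j)$. By \eqref{schur}, the nondegenerate real quadratic form $u^*\Delta u$ vanishes on $L$, so $\ell\le aj/2$.

Adding an element $U'$ of $\mathcal U$ to $y$ does not change $B$. So \eqref{schur} gives $(\Delta u)^*U'(\Delta u)=0$ for all $u\in L$. The space $L$ contains at least $\ell/a$ vectors that are independent over $\F$, and they impose independent conditions on $U'$. Therefore
\[
\dim\mathcal Y\le j+\frac{aj(j-1)}2+\ell\Big(r-j-\frac1a\Big).
\]
The right hand side is nondecreasing in $\ell$, and at $\ell=aj/2$ it equals $\frac j2(1+a(r-1))$.
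\end{proof}

This completes the proof of Theorem \ref{cones}.

\begin{remark}\label{compare}
Let $\F=\R$ and $m>r$, so that the critical exponent $p=2+2r/m$ is less than $4$. Let $V$ be spanned by the $x_{11}$ and $y_{11}$ axes. Then $\dim\pi_{V_\xi}(V)=1$ on a subspace of dimension $(r-1)m+1$. So $\alpha_2\ge\frac2p-\frac12>0$ unless $k-2\ge(r-1)m+1$. In the latter case $p\Dec_{p,p}(\cM|_{L_{k-2}})\ge(k-2)s$, and \eqref{betas} gives $2\beta_1\ge r/m$ when $q=p$. Thus the bound of \cite{GGO} loses a power of $R$ near the critical exponent, for every $k$.
\end{remark}

\subsection{Proof of Theorem \ref{good}}

Take $q=2$ and $s=t=\frac8{3d}$. For a good manifold, $H(1,0)$ is positive definite, and $\rank H(y)\ge d-1$ for all $y\ne0$. Hence $\iota(2)=0$, $\iota(1)\le(d+1)/2$ and $\iota(0)=d$. Since $s\le4/(d+1)$, we get $\Dec_{2,p}(\cM)=0$ from \eqref{dec2}. The first condition in \eqref{crit} now reads $4-\frac32ds\le0$, which holds.

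Also $Y(\cM,i)=0$ for $i\le d-2$, and $Y(\cM,d-1)\le1$. The second condition follows from $1\le\frac{4(d-1)}{3d}$, which holds for $d\ge4$. \qed

\subsection{Proof of Theorem \ref{counter}}

Here $H(y)=\sum_jy_jA_j$ has trace zero and $H(y)^2=|y|^2I$. So its eigenvalues are $\pm|y|$, each with multiplicity $d/2$.

(1) Let $f=\psi\circ L$, where $\psi$ is a fixed bump function and $L$ is an invertible affine map. Then $\|\widehat f\|_1=\|\widehat\psi\|_1$. The dispersive estimate $|Ef|\le|\det H(y)|^{-1/2}\|\widehat f\|_1$ and the trivial bound give $|Ef(x,y)|\lesssim(1+|y|)^{-d/2}$. By Plancherel's theorem in $x$,
\[
\|Ef\|_p^p\lesssim\|f\|_2^2\int_{\R^n}(1+|y|)^{-ds}\,dy\lesssim\|f\|_2^2\sim\|f\|_p^p\qquad\text{if }ds>n .
\]

(2) Take $S=RI$ in \eqref{chirp}. On the shell $R\le|y|\le R+1$, half of the eigenvalues of $S+H(y)$ are $O(1)$ and the others are comparable to $R$. So the integral is $\gtrsim R^{n-1-ds/2}$. This is unbounded if $s<2(n-1)/d$.

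(3) Take $q=2$ and $s=t=2(n-1)/d$. Since $Y(\cM,i)=0$ for $i<d$, the conditions \eqref{crit} reduce to
\[
p\Dec_{2,p}(\cM)\le n-3 .
\]
In \eqref{dec2}, the term $n'=0$ is negative. For $0<n'<n$ we have $\iota(n')\le d/2$, so these terms are at most $n-3$. It remains to show that
\begin{equation}\label{iso}
\iota(n)\le\frac{n-3}{2(n-1)}\,d .
\end{equation}
The Hopf map vanishes only at the origin, so in that case $\iota(3)=0$.

Now let $n=8j+1$ and $d=16^j$. Such systems exist: the Clifford algebra on $8j$ generators is the algebra of real $d\times d$ matrices, and one takes $A_n=A_1\cdots A_{n-1}$.

Consider the products $A_F=\prod_{i\in F}A_i$, where $F\subset\{1,\dots,n\}$ has even size. If $F\ne\emptyset$, then $A_F$ anticommutes with $A_i$ for $i\in F$, so it has trace zero. Thus these $2^{n-1}=d^2$ matrices form an orthogonal basis for the trace inner product. They are eigenvectors of
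\[
\Psi(X)=\frac1n\sum_iA_iXA_i ,
\]
with eigenvalues $1-2|F|/n$. The matrix $A_1\cdots A_n$ commutes with all of them, so it equals $\pm I$. Hence the $A_F$ with $|F|=n-1$ are the matrices $\pm A_i$.

Let $\Pi$ be the orthogonal projection onto a subspace of dimension $\ell$ on which $\bQ$ vanishes. Then $\Pi A_i\Pi=0$ for all $i$. So $\Pi$ is orthogonal to every $A_i$, and $\langle\Psi(\Pi),\Pi\rangle=0$. We argue as in Hoffman's bound for independent sets. The component of $\Pi$ along $I$ has squared norm $\ell^2/d$. Its other components have $|F|\le n-3$, and hence eigenvalues at least $-(n-6)/n$. Therefore
\[
0\ge\frac{\ell^2}d-\frac{n-6}n\Big(\ell-\frac{\ell^2}d\Big).
\]
This gives $\frac\ell d\le\frac{n-6}{2(n-3)}\le\frac{n-3}{2(n-1)}$, which proves \eqref{iso}. \qed

\appendix
\section{Epsilon removal}

We include Tao's argument \cite{Tao} in the form needed for arbitrary codimension.

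\begin{lemma}\label{removal}
Let $Q_1,\dots,Q_n$ be linearly independent and let $p\ge2$. Suppose that $\|Ef\|_{L^p(B_R)}\lesssim_\e R^\e\|f\|_p$ for all $\e>0$ and all $f$ supported in $[0,1]^d$. Then $\|Ef\|_{p_1}\lesssim\|f\|_p$ for every $p_1>p$.
\end{lemma}

\begin{proof}
Let $\|f\|_p=1$, so that $|Ef|\le1$. Let $\mathcal S$ be a finite $1$-separated subset of $\{|Ef|>\lambda\}$, and put $L=\max(\#\mathcal S,1/\lambda,L_0)$, with $L_0$ a large constant. It suffices to prove that $\lambda^p\#\mathcal S\lesssim_\e L^\e$ for every $\e>0$.

Put $R_0=1$ and $R_{l+1}=(LR_l)^{10}$, and fix an integer $N>2/\e$. For each $z\in\mathcal S$ there is $l<N$ with
\[
\#\big(\mathcal S\cap B(z,R_{l+1})\big)\le L^{1/N}\#\big(\mathcal S\cap B(z,R_l)\big).
\]
One value of $l$ serves at least $\#\mathcal S/N$ points. Let $\{z_j\}$ be a maximal $R_{l+1}$-separated set of such points. The balls $B(z_j,R_l)$ then contain at least $\#\mathcal S/(NL^{1/N})$ points of $\mathcal S$.

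Partition $[0,1]^d$ into cubes $\tau$ of side $\gamma\sim(L^2R_l)^{-1}$. Let $e_j(\xi)=e(z_j\cdot(\xi,\bQ(\xi)))$, and let $f_j$ be equal on each $\tau$ to the average of $fe_j$ over $\tau$. For $|z|\le R_l$,
\[
|Ef(z_j+z)-Ef_j(z)|\le C\gamma R_l\le\lambda/2 .
\]
By van der Corput's estimate for polynomial phases, for $j\ne j'$ the average of $e_j\overline{e_{j'}}$ over $\tau$ is $O((\gamma^2R_{l+1})^{-1/2})$, which is at most $1/L$. So on $\tau$, the sum $\sum_j|f_j|^2$ is at most twice the average of $|f|^2$. Since $p\ge2$, this gives $\sum_j\|f_j\|_p^p\lesssim1$.

Bernstein's inequality and the hypothesis give $\lambda^p\#(\mathcal S\cap B(z_j,R_l))\lesssim_{\e'}R_l^{\e'}\|f_j\|_p^p$. Sum over $j$. Since $R_l\le L^{C_N}$, the claim follows by taking $\e'$ small.
\end{proof}

\end{document}
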